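\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ii}{\mathcal{I}}
\newcommand{\ff}{\mathcal{F}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\title{The Maximal Rank Theorem via Secant Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Larson's Maximal Rank Theorem gives the Hilbert function of a general Brill--Noether curve in $\pp^r$. We derive it from two special cases due to Ballico and Ellia by a short induction, which uses no computer and no earlier interpolation theorem.
\end{abstract}

\section{Introduction}

A linear series presents a curve parametrically, and one would like to know how many equations of each degree the image satisfies. We consider this question for general curves over $\mathbb{C}$.

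For a curve of degree $d$ and genus $g$ in $\pp^r$, put
\[s = g-d+r \quad\text{and}\quad \rho = (r+1)d-rg-r(r+1) = d-r(s+1).\]
We call $s$ its \emph{speciality} and $(d,s)$ its \emph{type}. When $\rho\ge0$, Brill--Noether theory singles out one component of $\overline{M}_g(\pp^r,d)$ that dominates $\overline{M}_g$ and has nondegenerate general member. Its points are called \emph{BN-curves}. For $r\ge3$, a general BN-curve $C$ is smooth and embedded, with $h^1(\oo_C(1))=\max(s,0)$ and $H^1(\oo_C(k))=0$ for $k\ge2$. (These classical facts are recalled in the introduction of \cite{mrc}.) The following statement was conjectured by Severi.

\begin{thm}[Larson \cite{mrc}]\label{main}
Let $C\subset\pp^r$ be a general BN-curve, with $r\ge3$. For every $k\ge1$, the map $H^0(\oo_{\pp^r}(k))\to H^0(\oo_C(k))$ is injective or surjective.
\end{thm}

Earlier work had settled rational space curves \cite{hir}, nonspecial curves \cite{bens}, space curves \cite{be3}, and quadrics \cite{bal2,jp}. Larson's proof rests on a series of papers about interpolation, reducible BN-curves and hyperplane sections, surveyed in \cite{over}. It ends with a computer calculation lasting about two days.

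We give a proof that depends on none of those papers. Beyond standard facts, we use only the next two results, which also serve as starting points in \cite{mrc}. We do not reprove them.

\begin{thm}[Ballico and Ellia \cite{be3,berat}]\label{be}
\leavevmode
\begin{enumerate}
\item[(a)] Theorem~\ref{main} holds for $r=3$.
\item[(b)] For $r\ge4$, its conclusion holds for a general disjoint union of a rational curve of any degree and any number of lines.
\end{enumerate}
\end{thm}

As in \cite{hir,bens,mrc}, we degenerate $C$ to $C'\cup D$, with $D$ in a hyperplane $H$. Induction applies to $C'$ and to $D$. The difficulty is to show that the remaining points of $C'\cap H$, which are not general, impose independent conditions on the forms vanishing on $D$. Larson does this by adding unions of hyperplane sections to the inductive hypothesis. We show instead that suitable hyperplane sections impose independent conditions on \emph{every} linear system (Proposition~\ref{univ}). The induction can then be run on Theorem~\ref{main} itself, and the auxiliary statement \cite[Theorem~1.3]{mrc} is neither used nor reproved.

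Several ideas are borrowed. Specializing $C'$ to control $C'\cap H$ and then deforming it back is taken from \cite{mrc}. Section~\ref{sec:deg} adapts methods of Sernesi \cite{ser} and Larson \cite{rbn}, and a degeneration of Larson and Vogt \cite{lv}. Section~\ref{sec:int} proves a weak form of the theorem of \cite{lv}, using modifications of normal bundles as in \cite{hh,aly}. The closest precedents for Section~\ref{sec:hyp} are \cite{hyp} and the use of secant lines for quadrics in \cite{balun}; its differentiation argument is Terracini's.

\paragraph{Notation:} From now on $r\ge4$, and $H\subset\pp^r$ is a fixed hyperplane. The speciality of a curve in $H$ is computed in $H\simeq\pp^{r-1}$. A \emph{rational normal curve of degree $a$} is one in its own span $\pp^a$. For an integer $e\ge r-1$, which will be the degree of $D$, we write
\[e=(r-1)(q+1)+c \quad (0\le c\le r-2), \qquad
\lambda(e)=\begin{cases}3q+1&\text{if $r\ge5$;}\\ \max(1,4q+2c)&\text{if $r=4$.}\end{cases}\]
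The function $\lambda$ is nondecreasing, and $\lambda(e)\ge3q+1$.

\paragraph{Organization of the paper:} Section~\ref{sec:deg} constructs the reducible curves, and Section~\ref{sec:hyp} studies hyperplane sections. Section~\ref{sec:int} passes $D$ through general points. Section~\ref{sec:ind} gives the induction, apart from the choice of two integers, which is made in Appendix~\ref{app}.

\section{Degenerations}\label{sec:deg}

Unions of curves are regarded as stable maps, glued only at the specified points. Write $T=T_{\pp^r}$. We use the following standard facts \cite{acgh,hh,ser}.
\begin{enumerate}
\item[(F1)] A nondegenerate $X$ with $H^1(T|_X)=0$ is a BN-curve. This vanishing holds if $H^1(\oo_X(1))=0$, or if $X$ is a general BN-curve.
\item[(F2)] Let $X$ be nodal and immersed. Then $H^1(T|_X)=0$ implies $H^1(N_X)=0$, which implies that the space of stable maps is smooth at $X$. If $H^1(N_X(-\Delta))=0$, then evaluation at the marked points $\Delta$ is smooth. For a component $Y$, the bundle $N_X|_Y$ is obtained from $N_Y$ by allowing a simple pole at each node, in the direction of the other branch.
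\item[(F3)] A rational normal curve $R$ of degree $a$ has
\[T|_R\simeq\oo(a+1)^{a}\oplus\oo(a)^{r-a}\quad\text{and}\quad N_R\simeq\oo(a+2)^{a-1}\oplus\oo(a)^{r-a}.\]
Exactly one passes through $a+3$ points in linear general position in $\pp^a$.
\item[(F4)] The monodromy of a general hyperplane section of an integral curve is the full symmetric group.
\end{enumerate}
We often prove $H^1(E)=0$ on a reducible curve \emph{component by component}: we order the components, and check the vanishing on each one after twisting down by its nodes with the earlier ones. Also, vector fields on $H$ take arbitrary values at $r+1$ points in linear general position. Hence:
\begin{enumerate}
\item[(F5)] If $X$ is transverse to $H$ with $H^1(N_X)=0$, and $\Delta\subset X\cap H$ consists of at most $r+1$ points in linear general position in $H$, then $H^1(N_X(-\Delta))=0$.
\end{enumerate}

\begin{lm}\label{attach}
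Let $X$ be a BN-curve, and $R$ a rational normal curve of degree $a$ glued to $X$ at $j\ge1$ smooth points. Then $X\cup R$ is a BN-curve in each of these cases:
\begin{enumerate}
\item[(a)] $j\le a+1$, or $(a,j)=(r,r+2)$.
\item[(b)] $(a,j)=(r,r+3)$ and $\rho(X)\ge r$.
\item[(c)] $(a,j)=(r-1,r+1)$, $R\subset H$, $\rho(X)\ge1$, and the points are limits of points of $X_t\cap H$ for some family of general BN-curves $X_t\to X$.
\end{enumerate}
\end{lm}
\begin{proof}
The curve $R$ can follow any small motion of the points (within $H$, in case (c)), so we may take $X$ general. The configurations then form an irreducible family; in case (c) this uses (F4). It is enough to find one with $H^1(T|_{X\cup R})=0$, allowing $X$ to degenerate.

In case (a), (F3) gives $H^1(T|_R(-j))=0$, so any configuration works.

In case (b), use (a) to degenerate $X$ to $X_0\cup R'$, with $X_0$ a general BN-curve. If $g\ge r$, take $R'$ to be an $(r+1)$-secant rational normal curve of degree $r$. Otherwise $\rho=g-(r+1)s\ge r$ forces $s<0$, and we take $R'$ to be a $1$-secant line. Put $r+2$ of the points on $X_0$ and one on $R'$. The vanishing holds component by component, in the order $X_0,R,R'$.

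In case (c), degenerate $X$ to $X_0\cup L$, where $L$ is a $2$-secant line ($1$-secant if $g=0$). Take $r$ points of $X_0\cap H$ and the point $w=L\cap H$. After twisting down by the nodes on $X_0$, neither $T|_R$ nor $T|_L$ has $H^1$. The values at $w$ of their sections include $T_wH$ and $T_wL$ respectively, and these span $T_w\pp^r$. So the twisted bundle on $R\cup L$ has no $H^1$.
\end{proof}

Note that (b) lowers $\rho$ by $r$, and (c) lowers it by $1$.

\begin{lm}\label{limit}
Let $X=C'\cup_\Delta D$ be nodal and immersed, with $D\subset H$ and $C'$ transverse to $H$. Suppose
\[H^1(N_{C'}(-\Delta))=H^1(N_{D/H})=H^1(\oo_D(1)(\Delta))=0.\]
Then $H^1(N_X)=0$. Suppose further that $X$ is a BN-curve, $D$ is smooth and irreducible, and $0\ne\xi\in H^0(\oo_D(1)(\Delta))$. Then there are general BN-curves $X_t\to X$ such that the limit of $X_t\cap H$ contains $(C'\cap H)\smallsetminus\Delta$ and all zeros of $\xi$ outside $\Delta$.
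\end{lm}
\begin{proof}
The exact sequences
\begin{gather*}
0\to N_X|_{C'}(-\Delta)\to N_X\to N_X|_D\to0,\\
0\to N_{D/H}\to N_X|_D\to\oo_D(1)(\Delta)\to0
\end{gather*}
show that $H^1(N_X)=0$ and that $\xi$ lifts to $H^0(N_X)$. Take a general arc $X_t$ tangent to a lift. Near $D\smallsetminus\Delta$, the equation of $H$ pulls back to $t\xi+O(t^2)$.
\end{proof}

\begin{defi}\label{std}
Let $D\subset H$ be a general BN-curve of speciality $s''\ge0$, and $\Delta\subset D$ a general set of $n$ points. We call $C'\cup_\Delta D$ a \emph{standard curve} if $C'$ is a general union of:
\begin{itemize}
\item a BN-curve $Z\subset\pp^r$ through $n_0\in\{r,r+1\}$ points of $\Delta$, with $\rho(Z)\ge n_0-r$;
\item rational normal curves of degree $r$, each through $r$ further points of $\Delta$ and through one, two or three points of $Z$;
\item lines joining $Z$ to the remaining points of $\Delta$, and possibly to some general points of $H$.
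\end{itemize}
\end{defi}

Such a curve is immersed. Indeed, a rational normal curve through $r+2$ given points is determined by its tangent line at one of them. If a $3$-secant one were tangent to $Z$ at its first point on $Z$, it would stay fixed as the third point moved, and so would equal $Z$.

\begin{prop}\label{glue}
Let $X=C'\cup_\Delta D$ be a standard curve with $\rho(X)\ge0$ and $n>s''$. Then $C'$ and $X$ are BN-curves, and $H^1(N_{C'}(-\Delta))=H^1(N_X)=0$.
\end{prop}
\begin{proof}
By Lemma~\ref{attach}(a), $C'$ is a BN-curve. By (F5) and (F3), $H^1(N_{C'}(-\Delta))=0$ component by component, starting with $Z$. Since $\Delta$ is general and $n\ge h^1(\oo_D(1))$, Lemma~\ref{limit} gives $H^1(N_X)=0$.

It remains to specialize $X$ to a BN-curve whose normal bundle has no $H^1$. We specialize $(D,\Delta)$, letting $C'$ follow, and use induction on $s''$.

If $s''=0$, specialize $D$ to a rational normal curve $A\supset\Delta$ of degree $r-1$, together with $2$-secant lines. Lemma~\ref{limit} still applies. Build the resulting curve from $Z$ by attaching $A$, then the other components, leaving the $(r+3)$-secant curves for last. Each of those lowers $\rho$ by $r$, and the final value is nonnegative. So Lemma~\ref{attach} applies at every stage.

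If $s''>0$, specialize $D$ to $D_0\cup A$. Here $D_0\supset\Delta$ is general of speciality $s''-1$, and $A\subset H$ is a general rational normal curve through a set $\Delta'$ of $r+1$ general points of $D_0$. By induction $X_0=C'\cup D_0$ is a BN-curve, and $\rho(X_0)=\rho(X)+1$. The bundle $\oo_{D_0}(1)(\Delta)$ is nonspecial, with $r+1+n-s''\ge r+2$ sections. This has two consequences.

First, a nonzero section vanishes on $\Delta'$. So $X_0\cup A$ is a BN-curve by Lemmas~\ref{limit} and~\ref{attach}(c). Second, $H^1(\oo_{D_0}(1)(\Delta-\Delta'))=0$, whence $H^1(\oo_{D_0\cup A}(1)(\Delta))=0$. So $H^1(N_{X_0\cup A})=0$ by Lemma~\ref{limit}.
\end{proof}

\section{Hyperplane Sections}\label{sec:hyp}

Fix a \emph{frame}, meaning $r+1$ points in linear general position in $H$.

\begin{prop}\label{univ}
Let $W$ be any vector space of forms of a given degree on $H$. Let $Z\subset\pp^r$ be a general BN-curve of type $(r+1+m,u)$ through the frame, where $m,u\ge0$ and
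\begin{equation}\label{room}
u=0\quad\text{or}\quad m\ge ru+(r-1)^2.
\end{equation}
Then the other $m$ points of $Z\cap H$ impose $\min(m,\dim W)$ conditions on $W$. Each of them, taken alone, is a general point of $H$.
\end{prop}

Let $\ff(m,u)\subset H^m$ be the closure of the set of these $m$-tuples, in all orders. By (F4), the ordered hyperplane sections of BN-curves of a given type form an irreducible family. As $\operatorname{Aut}H$ acts simply transitively on frames, $\ff(m,u)$ is irreducible. It is also invariant under permutations.

\begin{lm}\label{moves}
Let $\Gamma\in\ff(m,u)$ be general, and let $v_1,\dots,v_r$ be distinct points taken from $\Gamma$ and the frame.
\begin{enumerate}
\item[(a)] Let $2\le j\le r$. Adjoining to $\Gamma$ any $j-1$ points of a rational normal curve of degree $j-1$ through $v_1,\dots,v_j$ gives a member of $\ff(m+j-1,u)$.
\item[(b)] Adjoining any $r$ points of $\overline{v_1v_2}\cup\dots\cup\overline{v_1v_r}$ gives a member of $\ff(m+r,u+1)$.
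\item[(c)] $\ff(1,0)=H$, and the projection $\ff(\binom r2,0)\to H^r$ is dominant.
\end{enumerate}
\end{lm}
\begin{proof}
Let $Z$ be a general curve giving $\Gamma$.

(a) Call the rational curve $A$. Then $Z\cup A$ is a BN-curve, to which Lemma~\ref{limit} applies by (F5). As $\oo_A(1)(\Delta)$ has degree $2j-1$, we may replace $v_1,\dots,v_j$ by $2j-1$ general points of $A$, and hence by any $2j-1$ points of $A$.

(b) Let $L$ be a general secant line of $Z$, and $w=L\cap H$. Since $w$ can specialize to each $v_i$, we may write $w=\sum w_iv_i$ with all $w_i\ne0$ and $w_1=1$. Fix distinct constants $\alpha_i$. The rational normal curve
\[A\colon t\mapsto\sum_{i=1}^r\frac{w_i}{t-\alpha_i}\,v_i\]
passes through $v_1,\dots,v_r,w$. By Lemma~\ref{attach}(c), $(Z\cup L)\cup A$ is a BN-curve, of speciality $u+1$. By Lemma~\ref{limit}, we may replace $v_1,\dots,v_r,w$ by any $2r$ points of $A$. In particular we may adjoin any $r$ points of $A$ to $\Gamma$. Now let $w\to v_1$. Setting $t=\alpha_i+\tau w_i$ shows that every point of $\overline{v_1v_i}$ is a limit of points of $A$.

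(c) Glue a twisted cubic transverse to $H$, at its three points on $H$, to a rational normal curve $A\subset H$ of degree $r-1$. By (F1) this is a BN-curve of type $(r+2,0)$. By Lemma~\ref{limit}, any $r+2$ points of $A$ are a limit of hyperplane sections. Since $r+2$ general points of $H$ lie on a rational normal curve, $\ff(1,0)=H$.

For $j=r$, the curve in (a) can be passed through two general points. Apply (a) in this way $\lfloor r/2\rfloor$ times, starting from $\ff(0,0)$ if $r$ is even and from $\ff(1,0)$ if $r$ is odd. This gives $r$ jointly general points among at most $\binom r2$. Any missing points are supplied by (a) with $j=2$.
\end{proof}

Write $V(-\Gamma)$ for the forms in $V$ that vanish on $\Gamma$.

\begin{lm}\label{terr}
Let $V$ be a space of forms, and $\ff\subset H^m$ an irreducible variety with a dominant projection to some factor. Suppose that, for general $\Gamma\in\ff$, all members of $V(-\Gamma)$ are singular at all points of $\Gamma$. Then $V(-\Gamma)=0$ for general $\Gamma$.
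\end{lm}
\begin{proof}
Take an arc $\Gamma_t=(v_i(t))$ through a general point, and $F_t\in V(-\Gamma_t)$. Differentiating $F_t(v_i(t))=0$ gives $\dot F_t\in V(-\Gamma_t)$. So the subspace $V(-\Gamma)$ is constant, and its members vanish at a general point of $H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{univ}]
After multiplying $W$ by a fixed form and enlarging it, we may assume $\dim W\ge m$. We pass from $\ff(0,0)$ to $\ff(m,u)$ by $\binom r2$ \emph{line steps} (Lemma~\ref{moves}(a) with $j=2$), then $u$ \emph{star steps} (Lemma~\ref{moves}(b)), then more line steps. Each family projects onto the one before. So by Lemma~\ref{moves}(c) and symmetry, each point is general, and from the first star step onward any $r$ points are jointly general.

Suppose the general member $\Gamma=(v_1,v_2,\dots)$ of one family imposes independent conditions on $W$, and put $W'=W(-\Gamma)\ne0$. We must find a member of the next family that does so too. For $\Gamma=\emptyset$ this follows from $\ff(1,0)=H$.

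\smallskip\noindent\emph{Line step.} By Lemma~\ref{terr}, some $F\in W'$ is nonsingular at some $v_i$. The lines from $v_i$ to the frame span $T_{v_i}H$, so $F$ is nonzero on one of them. Adjoin a general point of that line.

\smallskip\noindent\emph{Star step.} Here $\#\Gamma\le\binom r2+r(u-1)$, so \eqref{room} gives $\dim W'>\binom r2$. Let $\psi(j)$ be the number of conditions imposed on $W'$ by the lines joining one point of $\Gamma$ to $j$ others. By symmetry, $\psi(j)$ does not depend on the points chosen; consequently $\psi$ is concave. It suffices to prove $\psi(r-1)\ge r$, so suppose $\psi(r-1)\le r-1$.

Let $V\subset W$ consist of the forms that are singular at $v_1,\dots,v_{r-1}$ and vanish on the lines joining these points. We claim that
\begin{quote}
$V\cap W'$ has codimension at most $\binom r2$ in $W'$, and its members vanish on every line $\overline{v_iv_j}$ with $i\le r-1$.
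\end{quote}

Assume first that $\psi(r-1)=\psi(r-2)$. Then a member of $W'$ vanishing on $r-2$ of the lines at $v_i$ vanishes on all of them, and so is singular at $v_i$. Thus $V\cap W'$ is cut out by the lines joining $v_1,\dots,v_{r-1}$. Impose these one vertex at a time. At $v_{i+1}$, already $i$ lines have been imposed, so the rest give at most $\psi(r-2)-\psi(i)\le r-1-i$ conditions. The total is at most $\binom r2$.

Otherwise, concavity forces $\psi(j)=j$ for $j\le r-1$, so each line imposes one condition. By Lemma~\ref{terr} and symmetry, the derivative at $v_i$ toward $v_j$ is a nonzero functional on $W'$. It is therefore the condition imposed by $\overline{v_iv_j}$. So a member of $W'$ is singular at $v_i$ exactly when it vanishes on all the lines at $v_i$. In particular $V\cap W'$ is cut out by the $\binom r2$ lines joining $v_1,\dots,v_r$. This proves the claim.

For $j\ge r$, the lines from $v_j$ to $v_1,\dots,v_{r-1}$ span $T_{v_j}H$. Hence the members of $V\cap W'$ are singular at every point of $\Gamma$. Now vary $\Gamma$ with $v_1,\dots,v_{r-1}$ fixed. Then $V$ is fixed while $v_r$ sweeps out $H$, so $V\cap W'=0$ by Lemma~\ref{terr}. This contradicts $\dim W'>\binom r2$.
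\end{proof}

\section{Curves Through General Points}\label{sec:int}

\begin{prop}\label{interp}
A general BN-curve $D\subset H$ of degree $e$ passes through $r+2+2q$ general points of $H$. If its speciality $s''$ is nonnegative, it passes through $r+1+\lambda(e)$ general points.
\end{prop}
\begin{proof}
By (F1) and (F3), $D$ specializes to a general chain $R_0\cup\dots\cup R_q$ of rational normal curves of degree $r-1$, with $c$ lines attached to $R_0$. If $s''\ge0$, we take the lines $2$-secant, let $s''$ consecutive pairs of the $R_i$ meet in $r+1$ points, and let the other consecutive pairs meet in $r$ points. If $s''<0$, we use fewer nodes. By (F2), it suffices to place marked points $\Delta$ on this curve so that $H^1(N_{D/H}(-\Delta))=0$. We work component by component, with the lines last.

Let $E_i\subset R_i$ consist of the marked points and the nodes on $R_{i-1}$, and write $\deg E_i=r+2+b$. Since $N_{R_i/H}\simeq\oo(r+1)^{r-2}$, any $b\le0$ is allowed. This gives $r+2$ marked points on $R_0$ and two on each later $R_i$, proving the first assertion.

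Now let $s''\ge0$. A neighbor of $R_i$ has the form $t\mapsto\sum v_j/(t-\alpha_j)$, where the $r+1$ vectors $v_j$ sum to zero and represent the nodes (and an auxiliary point, if needed). Its tangent line at $v_l$ points toward $\sum_{j\ne l}v_j/(\alpha_l-\alpha_j)$. Let the $\alpha_j$ collide in pairs. In the limit we get at least $\lfloor r/2\rfloor$ general pairs $p,p'\in R_i$ at which $N_{R_i/H}$ is modified in the direction of $\overline{pp'}$. Each $2$-secant line gives one more pair on $R_0$. By semicontinuity, we may treat each $R_i$ using only these modifications, say at $P$ pairs.

Identify linear forms with polynomials in a coordinate $x$ on $R_i$. The conormal space at $p$ then consists of the polynomials $(x-p)^2f(x)$ with $\deg f\le r-3$. By Serre duality, the $H^1$ in question is dual to the space of polynomials $f(x,z)$ with
\[\deg_xf\le r-3,\qquad\deg_zf\le b-1,\qquad f(p,p')=f(p',p)=0\ \text{ for each pair.}\]
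This space is zero if $b=1$ and $2P>r-3$. It is also zero if
\begin{equation}\label{pairs}
\min(r-3,b-1)\le1\quad\text{and}\quad P>r+b-4.
\end{equation}
To see this, let $p'\to p$ in each pair, so that $f$ and $f_x-f_z$ vanish at $P$ points of the diagonal. The first condition gives $f=(x-z)f_1$, with $f_1$ a polynomial in one variable, and the second gives $f_1=0$.

For $r\ge5$ and $q\ge1$, take $b=1$ at the ends of the chain. Elsewhere $P\ge r-1$, and we take $b=2$. This gives $(r+3)+3(q-1)+2=r+1+\lambda(e)$ points.

For $r=4$, \eqref{pairs} allows $b=P-1$, which gives $4q+c+5$ points on the chain. Distinct tangent lines of a twisted cubic are skew, so $N_{D/H}$ restricts to $\oo(2)^2$ on each line. Each line therefore takes one more point, for a total of $4q+2c+5$. The remaining cases have $\lambda(e)=1$ and follow from the first assertion.
\end{proof}

\section{The Inductive Argument}\label{sec:ind}

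Theorem~\ref{main} holds for $k=1$ since $C$ is nondegenerate, and for $r=3$ by Theorem~\ref{be}(a). Let $r\ge4$ and $k\ge2$, and assume it for $(r,k-1)$ and $(r-1,k)$. Put
\[B'=h^0(\oo_{\pp^r}(k-1))=\binom{r+k-1}{k-1},\qquad B''=h^0(\oo_H(k))=\binom{r+k-1}{k}=\frac rk\,B'.\]

\begin{defi}
A \emph{splitting} is a choice of degrees and genera $(d',g')$ for $C'$ and $(e,g'')$ for $D$, and of a number $n$ of nodes, with $d=d'+e$ and $g=g'+g''+n-1$. We set
\[m=d'-n,\qquad\chi'=(k-1)d'+1-g',\qquad\chi''=ke+1-g''+m.\]
The splitting is \emph{light} if $\chi'<B'$ and $\chi''>B''$, \emph{heavy} if $\chi'>B'$ and $\chi''<B''$, and \emph{balanced} otherwise.
\end{defi}

\begin{prop}\label{horace}
Suppose that a splitting is balanced, and that a general BN-curve $D\subset H$ of degree $e$ and genus $g''$ passes through $n$ general points. Then Theorem~\ref{main} holds for $C$ in degree $k$, provided that either:
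\begin{enumerate}
\item[(a)] $D$ is nonspecial and $1\le1-g'\le n\le d'$; or
\item[(b)] the splitting is that of a standard curve with $n>s''$, in which $Z$ has speciality zero, or $n_0=r+1$ and $Z$ satisfies \eqref{room}. If $k=2$, we also require $d'\ge g'+r$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $W=H^0(\ii_{D\subset H}(k))$. We first find a BN-curve $X=C'\cup D$ with $C'$ and $D$ each general, such that the $m$ other points of $C'\cap H$ lie off $D$ and impose $\min(m,\dim W)$ conditions on $W$.

In case (a), let $C'$ be a general union of a rational curve and $-g'$ lines. Then $C'\cap H$ is general, as the parametrization $t\mapsto[1:\sum v_i/(t-\alpha_i)]$ shows. Pass $D$ through $n$ of these points, with at least one on each component. Then $H^1(\oo_X(1))=0$ component by component, starting with $D$. So $X$ is a BN-curve.

In case (b), the $m$ points of the standard curve have the required property by Proposition~\ref{univ}. (If $n_0=r<\deg Z$, complete the frame by a general point. This point and the free ends of the lines, being general, cause no difficulty.) Consider the spaces of curves $C'$ and $D$ with $n$ marked points in $H$. Both are smooth over $H^n$ at our curves, the first by Proposition~\ref{glue} and the second by generic smoothness. So we can deform $X$ until $C'$ is a general BN-curve. The property of the $m$ points is open, and $X$ remains a BN-curve because $H^1(N_X)=0$.

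In both cases we have the exact sequence
\[0\to\ii_{C'}(k-1)\to\ii_X(k)\to\ii_{X\cap H\subset H}(k)\to0,\]
with $h^0(\oo_{C'}(k-1))=\chi'$ and $h^0(\oo_{X\cap H}(k))=\chi''$. By induction or Theorem~\ref{be}(b), $C'$ has maximal rank in degree $k-1$. By induction, $D$ has maximal rank in degree $k$, and therefore so does $X\cap H$. As the splitting is balanced, the outer sheaves both have $H^0=0$ or both have $H^1=0$. The same holds for $\ii_X(k)$, and by semicontinuity for $\ii_C(k)$.
\end{proof}

\subsection{Nonspecial Curves}

Suppose $s\le0$. Given $r-1\le e<d$ and $j\ge0$, define a splitting by
\[g''=\min(g,e-r+1),\qquad h=g-g'',\qquad n=\min(r,h+1)+j,\qquad g'=h+1-n.\]
Note that $0\le h<d'$.

\begin{lm}\label{numns}
One of these splittings is balanced and has $n\le\min(d',r+2+2q)$.
\end{lm}
\begin{proof}
See Appendix~\ref{app:ns}.
\end{proof}

For this splitting, $D$ passes through $n$ general points by Proposition~\ref{interp}. If $g'\le0$, apply Proposition~\ref{horace}(a). If $g'>0$, then $s''=0$ and $n=r+j$. Apply Proposition~\ref{horace}(b) with $n_0=r$, taking $Z$ of type $(r+g',0)$, with $j$ lines to $\Delta$ and $d'-h-1$ lines to general points of $H$.

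\subsection{Special Curves}

Suppose $s\ge1$. Given $e\ge r-1$ and $\nu$, put
\[s''=\min(q,s-1),\qquad\sigma=s-1-s'',\qquad n=r+1+\nu,\qquad y=\lfloor\nu/r\rfloor.\]
Taking $D$ of speciality $s''$ defines a splitting, with $g'=m+1+\sigma$.

\begin{defi}
This splitting is \emph{admissible} if $m\ge0$, $0\le\nu\le\lambda(e)$, $n>s''$, and one of the following holds:
\[\text{(i) }\sigma\le2y;\qquad\text{(ii) }m\ge r(\sigma-2y)+(r-1)^2;\qquad\text{(iii) }\sigma=1\text{ and }n=2r.\]
\end{defi}

\begin{lm}\label{numsp}
There is a balanced admissible splitting, with $m=\sigma=0$ if $k=2$.
\end{lm}
\begin{proof}
See Appendix~\ref{app:sp}.
\end{proof}

We realize this splitting by a standard curve. In cases (i) and (ii), take $n_0=r+1$ and $Z$ of type $(r+1+m,u)$, where $u=\max(0,\sigma-2y)$. Use $y$ rational normal curves, meeting $Z$ in $y+\sigma-u$ points altogether, and $\nu-ry$ lines to $\Delta$. In case (iii), take $n_0=r$, with $Z$ of type $(r+m,0)$ and one rational normal curve meeting $Z$ in three points. Propositions~\ref{interp} and~\ref{horace}(b) now complete the proof of Theorem~\ref{main}. \qed

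\appendix

\section{Computations for Section~\ref{sec:ind}}\label{app}

In both lemmas we increase $d'$ until the splitting stops being light, and then correct any overshoot by changing $n$. The sum $\chi'+\chi''=kd+1-g$ is fixed. So if $\chi_-\le\chi_+$ are the two numbers $B'$ and $kd+1-g-B''$, then light means $\chi'<\chi_-$ and heavy means $\chi'>\chi_+$. For $k\ge3$, put
\[\kappa=k-2-\frac1r\quad\text{and}\quad\Phi=\frac{B''-B'/\kappa}{(k-1)(r-1)}=\frac{B''}{(k-1)(r-1)}\Big(1-\frac{k}{r\kappa}\Big).\]

\begin{lm}\label{est}
Let $k\ge3$.
\begin{enumerate}
\item[(a)] $B'\ge2r(k-1)-1$ and $B'\ge(k-1)(r+k-1)$. If $k\ge4$, then also $B'>(k-1)(3r+k-6)+(k-2)^2$.
\item[(b)] A light splitting with $(e,g'')=(r-1,0)$ has $d'\ge r+2$ and $\chi'<\kappa d'+r+2$.
\item[(c)] Let $k\ge5$. Then $\Phi\ge k/2$. If $k\ge9$, then $\Phi\ge2k/3$. If $r\ge5$ and $(r,k)$ is not one of $(5,5),(5,6),(6,5),(7,5)$, then $4\Phi\ge r^2+r+k$.
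\end{enumerate}
\end{lm}
\begin{proof}
(a) These hold for the smallest $k$. Raising $k$ by one raises $B'$ by $B''$, and raises each right side by at most $3r+4k-9\le B''$.

(b) From $\chi''>B''$ we get $d'\ge B''-k(r-1)+1\ge r+2$. It suffices to see that $\kappa d'+r+2\ge B'$. For $k=3$ the difference is at least $\frac{r-4}{r}(B''-2r+1)$. For $k\ge4$, use $k(r-1)\le\frac37B''$ and $B'\le\frac47\kappa B''$.

(c) Raising $k$ by one multiplies $\Phi$ by at least $\frac{(r+k)(k-1)}{k(k+1)}\ge\frac{k+1}k$. Raising $r$ by one multiplies it by at least $\frac{(r+k)(r-1)}{r^2}\ge\frac{r+2}r$. It remains to note that at $(r,k)=(4,5)$, $(4,9)$, $(5,7)$, $(6,6)$, $(8,5)$, the value of $\Phi$ exceeds $2.5$, $6$, $9.7$, $13$, $22$ respectively.
\end{proof}

\subsection{For Lemma~\ref{numns}}\label{app:ns}

Here $\chi'=(k-1)d'+\min(r-h,1)+j$. Take $j=0$, so that the bounds on $n$ hold. For $d'=1$ we have $\chi'=k\le B'$, which is not heavy. For $d'\ge r$ we have $\chi'\ge(k-2)d'+r+1$. So the splitting with $e=r-1$ is not light. For $k\ge3$ this follows from Lemma~\ref{est}(b); for $k=2$, the inequality $\chi''>B''$ gives $d'\ge r$, and so $\chi'\ge B'$.

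Increase $d'$ from $1$ until the splitting is not light. If it is balanced, we are done. Otherwise return to the previous, light, splitting. Each step raises $\chi'$ by at most $k-1$, so $k\ge3$ and some $j\le k-2$ gives $\chi'=\chi_-$. Then $n\le r+k-2$.

Since the next splitting was heavy, $(k-1)(d'+1)\ge B'$. Thus $d'\ge r+k-2\ge n$ by Lemma~\ref{est}(a). Finally we need $2q\ge k-4$, for which we may assume $k\ge5$. The light splitting has $\kappa d'<B'$ and $ke+d'>B''$. Hence
\[q+2>\frac e{r-1}>\frac{k-1}k\,\Phi\ge\frac{k-1}2,\]
as required. \qed

\subsection{For Lemma~\ref{numsp}}\label{app:sp}

Here
\[\chi'=(k-2)d'+n-\sigma\quad\text{and}\quad\chi''=(k-1)e+r-s''+m.\]
If $\sigma>0$, then $s''=q$, and $d\ge r(s+1)$ gives
\begin{equation}\label{e1}
m\ge r\sigma+q-c-\nu,\quad\text{and so}\quad d'\ge r\sigma+q+3.
\end{equation}
In particular, $\chi'\ge\kappa d'+n$ whenever $k\ge3$. If $\sigma>2y$, then $ry\ge\nu-r+1$ turns \eqref{e1} into
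\begin{equation}\label{e2}
m-r(\sigma-2y)\ge q+\nu-c-2r+2,\quad\text{and so}\quad m\ge q+\nu-2r+4.
\end{equation}
We also note that
\begin{equation}\label{e3}
r<n\le s''+1\ \text{ and }\ 0\le m\le k-2\quad\Longrightarrow\quad k\chi''>r\chi'.
\end{equation}
Indeed, in this case $\chi''>((k-1)(r-1)-1)n$ and $\chi'\le(k-1)n+(k-2)^2$. So $k\chi''-r\chi'>(r(k-1)^2-k^2)n-r(k-2)^2\ge0$.

Begin with $d'=n=\max(r+1,s)$. Then $e\ge(r-1)s$, so $s''=s-1$, $\sigma=0$ and $\nu\le q$. This splitting is admissible. It is not heavy: either $\chi'=(k-1)(r+1)\le B'$, or \eqref{e3} applies. If $k=2$, it is not light either, since $\chi'=n\ge B'$. So we may assume that it is light and $k\ge3$.

Increase $d'$ one unit at a time, always taking $\nu=\min(\lambda(e),d'-r-1)$. By Lemma~\ref{est}(b), we reach a first splitting that is not light, with $e\ge r-1$. There are two cases, according to its value of $m$.

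\paragraph{Case 1: $m=0$.} The previous splitting is light and also has $m=0$. So
\[q+2\ge\frac{e+1}{r-1}>\frac{B''-r}{(k-1)(r-1)}\ge\frac{r(r+4)}{12},\]
where the last bound is the value at $k=3$ and follows from convexity of $B''$ in $k$. Hence $3q\ge r-2$, and in particular $q\ge1$.

If the splitting is heavy, lower $\nu$ until $\chi'=\chi_+$. The last step raised $\chi'$ by at most $k-1$, so now $1\le m\le k-2$, with $\chi'\ge B'$ and $\chi''\le B''$. As $\chi'=(k-1)n+(k-2)m-\sigma$, Lemma~\ref{est}(a) gives
\begin{equation}\label{e4}
2n\ge4r-2+\sigma\ \text{ if }k=3,\qquad n\ge3r+k-5\ \text{ if }k\ge4.
\end{equation}
Thus $\nu\ge0$, and $n>s''$ by \eqref{e3}. If no lowering was needed, these two bounds are clear.

The splitting is now balanced, so we are done unless $\sigma>2y$. In that case $k\ge4$ and $m\ge1$ cannot both hold, since \eqref{e2} and \eqref{e4} would give $m\ge k-1$. Hence $m\le1\le q$, and \eqref{e1} gives $r\sigma\le\nu+r-2<r(y+2)$. This forces $y=0$, $\sigma=1$ and $n\le2r$.

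If $n=2r$, then (iii) holds. If $n<2r$, then $m=0$ by \eqref{e4}, and we use instead the splitting with $d'=n=2r$. It has the same $q$ and $\sigma$, because $d-2r\ge r(s-1)=r(q+1)$. It is admissible, because $r-1\le3q+1$. It is balanced, because $\chi'$ has increased to $2r(k-1)-1\le B'$.

\paragraph{Case 2: $m>0$.} Here $\nu=\lambda(e)$, and the last step raised $\chi'$ by at most $k-2$. Lower $\nu$ until $\chi'=\chi_-$. Then
\[\chi'\le B',\qquad\chi''\ge B'',\qquad\nu\ge\lambda(e)-k+3.\]
The previous splitting was light, so $(k-1)(e+1)>B''-B'/\kappa$, and therefore $q+2>\Phi$. Thus $2q\ge k-4$, trivially if $k\le4$ and by Lemma~\ref{est}(c) otherwise. It follows that $\nu\ge q$, and so $\nu\ge0$ and $n>s''$.

Suppose that (i) and (ii) both fail. We derive a contradiction by bounding $e$ from both sides. Eliminating $d'$ from $\kappa d'+n\le B'$ and $\chi''\ge B''$ gives
\begin{equation}\label{e5}
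\Psi(e):=\kappa\big(B''-(k-1)e-r+q\big)+(\kappa+1)\big(r+4-k+\lambda(e)\big)\le B'.
\end{equation}

First let $k\le4$. From $r\chi'\le k\chi''$ and \eqref{e1},
\[(r\kappa-k)d'+(r+k)n+q+3\le k\big((k-1)e+r-q\big).\]
Substitute $d'\ge q+2\nu-r+5$ from \eqref{e2}, together with $\nu\ge3q+4-k$ and $e\le(r-1)q+2r-3$. For $k=3$ this gives $(4r-9)q+r-1\le0$, which is impossible. For $k=4$ it gives $(5r-6)q\le r^2+8r-18$, and so $2q\le r$. If $r\ge5$, then \eqref{e5} yields the false inequality
\[\frac59\binom{r+3}4\le3e+r-q-\frac32(r+1+3q)\le\frac{6r^2+5r-42}4.\]
This leaves $(r,k)=(4,4)$ with $e\le11$.

Now let $k\ge5$. By \eqref{e2}, the failure of (ii) gives $q+\nu-c\le r^2-2$. Hence
\[4q\le r^2+r+k-8\ \text{ if }r\ge5,\qquad5q+c\le k+11\ \text{ if }r=4.\]
By Lemma~\ref{est}(c), this contradicts $q+2>\Phi$ except for eight pairs $(r,k)$. For $(5,5)$ we can also exclude $q=6$: there $\nu\ge17$ and $d'\ge40$, so $\kappa d'+n\ge135>B'$. What remains is listed below. The minimum of $\Psi$, rounded down to one decimal place, occurs at $e=9$ in the first column and at the largest $e$ in the others.
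\[
\begin{array}{c|ccccccccc}
(r,k)&(4,4)&(4,5)&(4,6)&(4,7)&(4,8)&(5,5)&(5,6)&(6,5)&(7,5)\\\hline
e\le&11&13&14&14&14&27&35&54&89\\
\min\Psi&43.5&72&134.2&264&487.5&126.4&260.6&237&497.4\\
B'&35&70&126&210&330&126&252&210&330
\end{array}
\]
Every column contradicts \eqref{e5}, so the splitting is admissible. \qed

\end{document}
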